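\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\ph}{\varphi}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\head}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\nobreak\bigskip\noindent}
\newcommand{\pp}[1]{\par\medskip\noindent{\bf #1}}
\begin{document}
\title[Maps from arrangement complements to tori]{The rank of maps from complex hyperplane arrangement complements to tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a morphism from the complement of a complex hyperplane arrangement to an algebraic torus depends on at most $4m$ independent linear forms if its image has dimension $m$ and is of log general type. The bound is attained for every $m$. It follows that the largest rank of a simple minimal depth-three identity with $k$ terms is exactly $4(k-2)$ over every field of characteristic zero.
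\end{abstract}
\maketitle

\head{Introduction}%
In \cite{PY}, J.V.~Pereira and S.~Yuzvinsky studied pencils of hypersurfaces having at least three members which are unions of hyperplanes. Such pencils govern the first resonance varieties of arrangements, see \cite{FY}. They proved that a pencil of this kind depends on at most five variables, and gave examples with four. The simplest one comes from the identity
$$(x_1^2-x_2^2)(x_3^2-x_4^2)+(x_1^2-x_3^2)(x_4^2-x_2^2)+(x_1^2-x_4^2)(x_2^2-x_3^2)=0.\leqno(0.1)$$

These pencils are maps from arrangement complements to curves of log general type. Targets of higher dimension appear in \cite{CDFV} in connection with vanishing products of logarithmic forms. When the target lies in a hyperplane, bounding the number of variables is the rank problem for depth-three identities, which was raised by Z.~Dvir and A.~Shpilka \cite{DS}.

In this paper we find the optimal bound for targets of any dimension. Let $V$ be a finite-dimensional complex vector space, and $E\subset V\setminus\{0\}$ a finite spanning set of pairwise nonproportional vectors. We view them as linear forms on $V^*$, and write $U\subset V^*$ for the complement of their kernels. Let $T$ be an algebraic torus with cocharacter group $N={\rm Hom}(\C^*,T)$, written additively. Every morphism $\ph:U\to T$ has a unique expression
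$$\ph(x)=c\,\prod_{\ell\in E}w_\ell\bigl(\ell(x)\bigr)\qquad(c\in T,\ w_\ell\in N).\leqno(0.2)$$
Its {\it rank} $\rk\ph$ is the dimension of the span of the $\ell$ with $w_\ell\ne0$. Let $Y\subset T$ be the closure of $\ph(U)$. Recall that $Y$ is of log general type if and only if its stabilizer $\{t\in T\mid tY=Y\}$ is finite. Only the latter condition will be used.

\pp{Theorem~1.} {\it If $Y$ has finite stabilizer and $m=\dim Y$, then
$$\rk\ph\les4m.$$
For every $m$ there is an example where equality holds.}
\medskip

For $m=1$ this lowers the bound of \cite{PY} from five to four. For $m\ges2$ we know of no earlier bound which depends on $m$ alone.

A {\it depth-three identity} over a field $K$ is a relation
$$P_1+\cdots+P_k=0\qquad(k\ges2),\leqno(0.3)$$
where each $P_i$ is a nonzero constant times a product of polynomials of degree one. It is {\it simple} if no factor is common to all the $P_i$, and {\it minimal} if no proper nonempty subsum vanishes. Its {\it rank} is the dimension of the span of all the factors.

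\pp{Theorem~2.} {\it Let $(0.3)$ be a simple minimal identity of rank $r$ over a field $K$ of characteristic zero. Then
$$r\les4\,{\rm trdeg}_K\,K(P_1/P_k,\dots,P_{k-1}/P_k)\les4(k-2).$$
For every such $K$ and every $k\ges2$, the value $4(k-2)$ is attained.}
\medskip

Dvir and Shpilka conjectured a bound linear in $k$. The first bound independent of the degrees was obtained over $\R$ by N.~Kayal and S.~Saraf \cite{KS}. It was improved to $3k^2$ by N.~Saxena and C.~Seshadhri \cite{SS}, and their method combined with \cite{DSW} gives $O(k^2)$ over $\C$. In positive characteristic the rank is unbounded already for $k=3$, see Remark~(2.8)\,(ii). Theorem~1 is stronger than a bound in terms of $k$, since $\dim Y$ does not control the number of terms in the equations of $Y$.

To prove the inequality of Theorem~1 we may translate $Y$, delete the $\ell$ with $w_\ell=0$, and shrink $V$. So we assume from now on that
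$$c=1,\qquad w_\ell\ne0\ \ (\ell\in E),\qquad\hbox{$Y$ has finite stabilizer.}\leqno(0.4)$$
Then $\rk\ph=\dim V$. A {\it flat} is a subspace of $V$ spanned by a subset of $E$. For a flat $F$, set
$$w_F:=\sum_{\ell\in E\cap F}w_\ell,\qquad\ph_F:=\prod_{\ell\in E\cap F}w_\ell(\ell),\qquad\ph^F:=\prod_{\ell\in E\setminus F}w_\ell(\ell)\big|_{F^\perp}.$$
These maps are defined on arrangement complements $U_F\subset F^*$ and $U^F\subset F^\perp=(V/F)^*$. Let $Y_F$ and $Y^F$ be the closures of their images. We call $F$ {\it horizontal} if $w_F=0$ and $Y$ is the closure of the product $Y_FY^F$. A horizontal flat allows us to split the rank into two parts.

\pp{Proposition~1.} {\it Let $G$ be a horizontal flat. Then $Y_G$ and $Y^G$ have finite stabilizers, and
$$\dim Y_G+\dim Y^G=m.\leqno(0.5)$$
Moreover, there is a horizontal flat $X\supset G$ such that}
$$\dim Y_X=\dim Y_G,\qquad\rk\ph=\rk\ph_X+\rk\ph^G.\leqno(0.6)$$

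We say that $\ph$ is {\it primitive} if $\dim Y_G=m$ for every nonzero horizontal flat $G$. Proposition~1 reduces Theorem~1 to this case. A flat $X$ is called {\it decomposable} if
$$X=X_1\oplus X_2\quad\hbox{with}\quad X_1,X_2\ne0,\quad E\cap X\subset X_1\cup X_2.$$
For a flat $G$, we denote by $E/G$ the set of nonzero images of the elements of $E$ in $V/G$, where proportional vectors are identified.

\pp{Proposition~2.} {\it If $\ph$ is primitive and $m\ges1$, there is a flat $G$ of dimension $m+1$ such that $E/G$ has no decomposable flat of dimension $m+1$.}
\medskip

We combine this with the following statement of Sylvester--Gallai type, in which $\ph$ plays no role.

\pp{Proposition~3.} {\it Let $j\ges2$. A finite set spanning a complex vector space of dimension at least $2j$ has a decomposable flat of dimension $j$.}
\medskip

The case $j=2$ is a theorem of L.M.~Kelly \cite{Ke}, and we use it to start an induction. Decomposable flats with a one-dimensional summand are known to exist under stronger assumptions on the dimension, see \cite{GK} and \cite{DSW}. The value of the constant matters here. Indeed, Propositions~2 and 3 give
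$$\rk\ph\les3m+2\quad\hbox{if $\ph$ is primitive,}\leqno(0.7)$$
and this is at most $4m$ exactly when $m\ges2$. The case $m=1$ is covered by the next assertion.

\pp{Proposition~4.} {\it Let $P_1,P_2,P_3$ be pairwise coprime products of complex linear forms of degree $d\ges1$ with $P_1+P_2+P_3=0$. Then their linear factors span a space of dimension at most four.}
\medskip

Several ideas are taken from earlier work. The flat $G$ of Proposition~2 is a geometric version of the nucleus of \cite{SS}, where a Sylvester--Gallai theorem is also applied modulo the nucleus. Induction by contraction of a flat, starting from Kelly's theorem, is the method of \cite{GK}. The planar Lemma~(3.1) is a form of T.~Abe's theorem \cite{Ab} on double points of supersolvable line arrangements. The proof of Proposition~4 is a three-colored version of the scaling and trace estimate of \cite{DSW}, see also \cite{BP}.

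Section~1 contains elementary facts on subvarieties of tori, flats and Hermitian metrics. Propositions~1 and 2 and the two theorems are proved in Section~2. Sections~3 and 4, which do not depend on Section~2, are devoted to Propositions~3 and 4.

\head{1. Preliminaries}%
We collect here four auxiliary facts.

\pp{Lemma~1.1.} {\it Let $A,B\subset T$ be irreducible closed subvarieties such that the closure $C$ of $AB$ has finite stabilizer. Then $A$ and $B$ have finite stabilizers, and $\dim C=\dim A+\dim B$.}

\medskip\noindent
{\it Proof.} (For arguments of this type on abelian varieties, see \cite{De}.) The stabilizers of $A$ and $B$ are contained in that of $C$. We identify all tangent spaces with subspaces of ${\rm Lie}\,T=N\otimes\C$ by translation.

For $u\in N\setminus\{0\}$, the smooth points $y\in C$ with $u\in T_yC$ form a proper closed subset of the smooth locus. Otherwise the invariant vector field $u$ would be tangent to $C$, and $u(\C^*)$ would stabilize $C$. Since $N$ is countable, there is a smooth point $y$ of $C$ which belongs to $AB$ and satisfies $T_yC\cap N=0$.

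Suppose $\dim A+\dim B>\dim C$. Then the fiber of $A\times B\to C$ over $y$ has positive dimension, so $A\cap yB^{-1}$ contains an irreducible curve $\Gamma$. For a smooth point $a\in\Gamma$, the translate $ya^{-1}\Gamma$ lies in $C$ and passes through $y$. Hence $T_a\Gamma\subset T_yC$. Some character of $T$ is nonconstant on $\Gamma$, and has a zero on the smooth completion of $\Gamma$. Near this zero, $\Gamma$ is parametrized by $\gamma(t)=u(t)h(t)$ with $u\in N\setminus\{0\}$ and $h$ a $T$-valued map holomorphic at $0$. The vectors $t\gamma'(t)/\gamma(t)\in T_yC$ tend to $u$ as $t\to0$. So $u\in T_yC$, which is a contradiction. \qed

\pp{1.2.~Degeneration along a flat.} Let $F$ be a flat. Take $x\in U^F$, and $\xi\in V^*$ with $\xi|_F\in U_F$. For small $t\ne0$ we have $x+t\xi\in U$ and
$$\ph(x+t\xi)=w_F(t)\,\ph_F(\xi|_F)\prod_{\ell\in E\setminus F}w_\ell\bigl(\ell(x+t\xi)\bigr).$$
Letting $t\to0$, we get
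$$Y_FY^F\subset Y\quad\hbox{if}\quad w_F=0.\leqno(1.2.1)$$
No hypothesis on the stabilizer is needed for this.

Under (0.4) we have $w_V=0$, because $\ph(tx)=w_V(t)\ph(x)$. In particular, $V$ is horizontal.

Two elements of $E\setminus F$ belong to the same {\it class modulo} $F$ if their images in $V/F$ are proportional. The {\it weight} of a class is the sum of the $w_\ell$ over its members. Then $\ph^F$ has the form (0.2) for the set $E/F$, with these weights as exponents. Some of them may vanish, so $\rk\ph^F$ can be smaller than $\dim V/F$.

\pp{Lemma~1.3.} {\it Let $W$ be a vector space spanned by a finite set $E'$ of nonzero vectors, and let $b_0\in E'$. Let $I$ be the intersection of all the flats of codimension one in $W$ which do not contain $b_0$. Then there is a decomposition
$$W=W'\oplus W''\quad\hbox{with}\quad I\subset W',\quad b_0\in W'',\quad E'\subset W'\cup W'',$$
where $W'$ may be zero.}

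\medskip\noindent
{\it Proof.} Choose a basis $B\subset E'$ containing $b_0$, with dual basis $\{b^*\}$. Join two elements of $B$ by an edge if some vector of $E'$ has nonzero coordinates at both. Let $W''$ be spanned by the connected component of $b_0$, and $W'$ by the rest of $B$. Then $E'\subset W'\cup W''$. We show that $b^*$ vanishes on $I$ for each $b$ in this component, by induction on the distance $n$ from $b_0$ to $b$. The case $n=0$ is clear.

Take a shortest path $b_0,b_1,\dots,b_n=b$, and $v_i\in E'$ having nonzero coordinates at $b_{i-1}$ and $b_i$. The coordinates of $v_i$ at the other vertices of the path are zero, since the path is shortest. So we get a new basis on replacing $b_1,\dots,b_n$ by $v_1,\dots,v_n$. Its elements other than $b_0$ span a flat of codimension one not containing $b_0$. This flat is the kernel of a form $\sum_{i=0}^nc_ib_i^*$ with all $c_i\ne0$. The form vanishes on $I$, and so do $b_0^*,\dots,b_{n-1}^*$ by induction. Hence $b_n^*$ vanishes on $I$. \qed

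\pp{1.4.~Balanced metrics.} Let $\mu_\ell$ $(\ell\in E)$ be positive numbers. Put $r=\dim V$, and $\mu(W)=\sum_{\ell\in E\cap W}\mu_\ell$ for a subspace $W$. Assume
$$\mu(W)<\frac{\dim W}r\,\mu(V)\quad\hbox{for every flat}\ \ 0\ne W\ne V.\leqno(1.4.1)$$
Then there is a Hermitian metric on $V$ such that the orthogonal projections $\Pi_\ell$ onto the lines $\C\ell$ satisfy
$$\sum_{\ell\in E}\mu_\ell\,\Pi_\ell=\frac{\mu(V)}r\,{\rm id}.\leqno(1.4.2)$$

This is well known (see \cite{Ba}, \cite{Fo}), and we recall the proof. Note that (1.4.1) extends to all proper nonzero subspaces. Fix a reference metric, and consider $\Phi(h)=\sum_\ell\mu_\ell\log h(\ell,\ell)$ on the space of metrics $h$ of determinant one.

Take a sequence of metrics leaving every compact set, with eigenvalues $e^{a_1}\les\cdots\les e^{a_r}$. After passing to a subsequence, their orthonormal eigenbases converge. Let $W_i$ be the span of the first $i$ vectors of the limit basis. For $\ell\in W_i\setminus W_{i-1}$ we have $\log h(\ell,\ell)\ges a_i-O(1)$. As $\sum_ia_i=0$, this gives
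$$\Phi(h)\ges\sum_{i<r}(a_{i+1}-a_i)\Bigl(\frac ir\,\mu(V)-\mu(W_i)\Bigr)-O(1)\longrightarrow\infty.$$
So $\Phi$ attains a minimum. There we have $\sum_\ell\mu_\ell\tr(A\Pi_\ell)=0$ for every traceless Hermitian operator $A$, which is (1.4.2).

\head{2. Proofs of the theorems}%
Here we prove Propositions~1 and 2, and then deduce the theorems with the help of Propositions~3 and 4. Condition (0.4) is in force up to (2.5).

\pp{Lemma~2.1.} {\it Let $G$ be a horizontal flat, and let $F$ be the flat spanned by $G$ and the classes modulo $G$ of nonzero weight. Let $X$ be a flat with $X\cap F=G$. Then $X$ is horizontal, and $Y^X$ is a translate of $Y^G$.}

\medskip\noindent
{\it Proof.} The set $E\cap(X\setminus G)$ is a union of classes modulo $G$ of weight zero. Hence $w_X=w_G=0$, and the product of the $w_\ell(\ell)$ over this set is a constant $a\in T$ on $G^\perp$. Applying (1.2.1) to $\ph_X$ and its flat $G$, we get $aY_G\subset Y_X$.

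As a rational map, $\ph^G$ factors through the projection $G^\perp\to(F/G)^*$. It is regular on $U^X\subset G^\perp$, where it equals $a\ph^X$. The projection $X^\perp\to(F/G)^*$ is surjective because $X\cap F=G$. Therefore $aY^X=Y^G$. By (1.2.1) we conclude that
$$Y_GY^G\subset Y_XY^X\subset Y.$$
So $X$ is horizontal. \qed

\pp{2.2.~Proof of Proposition~1.} The first assertion follows from Lemma~(1.1). Let $F$ be as in Lemma~(2.1), so that $\rk\ph^G=\dim F/G$. Choose elements of $E$ whose images form a basis of $V/F$, and let $X$ be spanned by them and $G$. Then $X\cap F=G$ and $X+F=V$. By Lemma~(2.1), $X$ is horizontal and $\dim Y^X=\dim Y^G$. So $\dim Y_X=\dim Y_G$ by (0.5) for $X$ and $G$. Finally,
$$\rk\ph=\dim V=\dim X+\dim F/G=\rk\ph_X+\rk\ph^G.$$
This proves Proposition~1.

\pp{2.3.~Horizontal flats from arcs.} Consider a chain of flats
$$0=G_0\subsetneq G_1\subsetneq\cdots\subsetneq G_s=V,$$
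and put $E_i=E\cap(G_i\setminus G_{i-1})$. Let $Z(G_\bullet)\subset T$ be the closure of the set of points
$$\prod_{i=1}^s\ \prod_{\ell\in E_i}w_\ell\bigl(\xi_i(\ell)\bigr),\leqno(2.3.1)$$
where $\xi_i$ runs over the linear functions on $G_i/G_{i-1}$ which vanish at no element of $E_i$.

Define $Y^\circ\subset Y$ by removing those $Z(G_\bullet)$ which are proper subsets of $Y$, and also the sets
$$\{y\in Y\mid u(\C^*)\,y\subset Y\}\qquad(u\in N\setminus\{0\}).$$
We have removed countably many proper closed subsets. So a dominant map to $Y$ sends a very general point into $Y^\circ$. Moreover, a closed subvariety of $Y$ which meets $Y^\circ$ has finite stabilizer.

\pp{Claim.} {\it Let $\gamma$ be a meromorphic map from a disk to $V^*$ sending the punctured disk into $U$. Assume that $\ph(\gamma(t))$ tends to a point $y\in Y^\circ$ as $t\to0$. Then for each integer $n$, the flat spanned by the $\ell\in E$ with $\ord_t\ell(\gamma(t))>n$ is horizontal.}

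\medskip\noindent
{\it Proof.} Let $n_1>\cdots>n_s$ be the orders of the functions $\ell(\gamma(t))$ for $\ell\in E$. Let $G_i$ be spanned by the $\ell$ of order at least $n_i$. Every element of $G_i$ has order at least $n_i$, so $E_i$ consists of the $\ell\in E$ of order exactly $n_i$. The coefficient of $t^{n_i}$ is a linear function $\xi_i$ on $G_i/G_{i-1}$ which is nonzero on $E_i$. Put $u=\sum_in_i\sum_{\ell\in E_i}w_\ell$. Then $u(t)^{-1}\ph(\gamma(t))$ tends to the point (2.3.1). It follows that $u=0$ and $y\in Z(G_\bullet)$.

Now let the $\xi_i$ be arbitrary as in (2.3.1), and extend them to $\tilde\xi_i\in G_{i-1}^\perp$. On the arc $\sum_it^{n_i}\tilde\xi_i$, a form $\ell\in E_i$ has leading term $\xi_i(\ell)t^{n_i}$. Since $u=0$, the map $\ph$ tends to (2.3.1) along this arc. Thus $Z(G_\bullet)\subset Y$, and equality holds because $y\in Y^\circ$.

Multiplying $\xi_1,\dots,\xi_j$ by a common scalar shows that $w_{G_j}(\C^*)$ stabilizes $Z(G_\bullet)=Y$. So $w_{G_j}=0$ for all $j$. We can therefore take the limits of $\ph_{G_j}$ and $\ph^{G_j}$ along the arcs
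$$\sum_{i\les j}t^{n_i}\tilde\xi_i|_{G_j}\qquad\hbox{and}\qquad\sum_{i>j}t^{n_i}\tilde\xi_i.$$
They are the products of the factors of (2.3.1) with $i\les j$ and with $i>j$ respectively. Hence $Y=Z(G_\bullet)$ is contained in the closure of $Y_{G_j}Y^{G_j}$. Together with (1.2.1), this shows that each $G_j$ is horizontal. \qed

\pp{2.4.~Proof of Proposition~2.} If $H$ is a nonzero horizontal flat, then $\ph_H$ is homogeneous of degree zero, and its image has dimension $m$ by primitivity. So
$$\dim H\ges m+1.\leqno(2.4.1)$$

Let $G$ be a minimal nonzero horizontal flat. By (0.5), $\ph^G$ is constant, that is, all classes modulo $G$ have weight zero. Lemma~(2.1) then applies with $F=G$. Thus every flat $X\supset G$ is horizontal, $\ph^X$ is a constant $c_X$, and we have a dominant morphism
$$\psi_X:=c_X\ph_X:U_X\to Y.$$

We first prove the following assertion for flats $X\supset G$.

\smallskip\noindent
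$(*)$ {\it Let $C\subset U_X$ be an irreducible curve which is mapped by $\psi_X$ to a point $y\in Y^\circ$. Then there is a nonzero horizontal flat $H\subset X$ such that no vector of $H$ restricts to a nonzero constant function on $C$.}

\smallskip
Indeed, some $\ell\in E\cap X$ is nonconstant on $C$, and has a zero on the smooth completion of $C$. Let $\gamma(t)\in X^*$ parametrize $C$ near this zero, and lift it to $\tilde\gamma(t)\in V^*$ by a linear section. Take $x\in U^X$, and $n>0$ so large that $t^n\tilde\gamma(t)\to0$. Since $w_X=0$, we have
$$\lim_{t\to0}\ph\bigl(x+t^n\tilde\gamma(t)\bigr)=y.$$
By the Claim in (2.3), the span $H$ of the $\ell\in E\cap X$ with $\ell(\gamma(t))\to0$ is horizontal. It is nonzero, and all its vectors tend to zero along $\gamma$. So $(*)$ holds.

Suppose $\dim G>m+1$, and fix $\ell_0\in E\cap G$. By homogeneity, $\psi_G$ is dominant on $U_G\cap\{\ell_0=1\}$, which has dimension greater than $m$. So this set contains a curve as in $(*)$. We get a nonzero horizontal flat $H\subset G$ with $\ell_0\notin H$, contrary to the minimality of $G$. Hence $\dim G=m+1$.

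Suppose next that $E/G$ has a decomposable flat of dimension $m+1$. This means that there are flats $X,X_1,X_2$ containing $G$ with
$$X/G=X_1/G\oplus X_2/G,\qquad E\cap X\subset X_1\cup X_2,$$
where the numbers $e_i=\dim X_i/G$ are positive and $e_1+e_2=m+1$. Then $U_X$ is the fiber product of $U_{X_1}$ and $U_{X_2}$ over $U_G$.

Choose a very general point $(a_1,a_2)\in U_X$, and let $\xi$ be its image in $U_G$. We may assume that $\psi_X(a_1,a_2)$, $\psi_{X_1}(a_1)$ and $\psi_{X_2}(a_2)$ lie in $Y^\circ$. We may also assume that $\xi$ does not vanish identically on any of the finitely many nonzero subspaces $H\cap G$ with $H$ a flat.

Let $A_i\subset U_{X_i}$ be the fiber over $\xi$. It is a nonempty open subset of an affine space of dimension $e_i$. Let $B_i$ be the closure of $\ph_{X_i}(A_i)$. On $A_1\times A_2$ we have
$$\psi_X(x_1,x_2)=c_X\,\ph_G(\xi)^{-1}\,\ph_{X_1}(x_1)\,\ph_{X_2}(x_2).$$
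So a translate of the closure of $B_1B_2$ lies in $Y$ and meets $Y^\circ$. It has finite stabilizer, and Lemma~(1.1) gives
$$\dim B_1+\dim B_2\les m<e_1+e_2.$$

Thus $\dim B_i<e_i$ for some $i$. Then $A_i$ contains an irreducible curve $C$ through $a_i$ on which $\psi_{X_i}$ is constant. Let $H\subset X_i$ be given by $(*)$. A vector $v\in H\cap G$ has the constant value $\xi(v)$ on $C$, so $\xi(v)=0$. By the choice of $\xi$ we get $H\cap G=0$. Hence $\dim H\les e_i\les m$, contradicting (2.4.1). This proves Proposition~2.

\pp{2.5.~Proof of the inequality in Theorem~1.} We use induction on $m$. If $m=0$, then $\ph$ is constant and has rank zero.

Let $m=1$. The curve $Y$ is unirational, so its smooth completion is $\PP^1$. The resulting rational map from $\PP^1$ to $T$ is a constant times $\prod_{s=1}^qu_s(z_s)$. Here the $z_s$ are pairwise nonproportional linear forms on $\C^2$, and the $u_s\in N$ are nonzero with sum zero. We have $q\ges3$, since $Y$ is not a coset of a subtorus.

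As $w_V=0$, the map $\ph$ lifts to a rational map $[P:Q]$ to $\PP^1$, where $P,Q$ are coprime forms of the same positive degree. The forms $P_s=z_s(P,Q)$ are pairwise coprime, and $\ph$ is a constant times $\prod_su_s(P_s)$. By unique factorization, each $P_s$ is a constant times a product of elements of $E$, and each element of $E$ divides some $P_s$. Every $P_s$ is a linear combination of $P_1$ and $P_2$, so the factors of $P_1$ and $P_2$ span $V$. After rescaling we have $P_1+P_2+P_3=0$, and Proposition~4 gives $\dim V\les4$.

Let $m\ges2$. If $\ph$ is not primitive, there is a nonzero horizontal flat $G$ with $\dim Y_G<m$. We have $\dim Y_G>0$, because $\ph_G$ is nonconstant by (0.4). Take $X$ as in Proposition~1. The inductive hypothesis applies to $\ph_X$ and $\ph^G$, and gives
$$\rk\ph=\rk\ph_X+\rk\ph^G\les4\dim Y_G+4\dim Y^G=4m.$$
If $\ph$ is primitive, take $G$ as in Proposition~2. Proposition~3 with $j=m+1$ shows that $\dim V/G\les2m+1$. So $\rk\ph\les3m+2\les4m$.

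\pp{2.6.~Proof of the inequalities in Theorem~2.} The identity and its factors are defined over a finitely generated subfield of $K$, which embeds in $\C$. Simplicity, minimality, rank and transcendence degree are unchanged by extension of scalars. So we may assume $K=\C$.

We homogenize the $P_i$ to their largest degree with a new variable. This variable does not divide a term of the largest degree, so the identity remains simple. It also remains minimal, the transcendence degree is unchanged, and the rank does not decrease.

Let $E$ be the set of linear factors up to scalars, and consider
$$\ph=[P_1:\cdots:P_k]:U\to T=(\C^*)^k/\C^*.$$
Simplicity says that $w_\ell\ne0$ for all $\ell\in E$. So $\rk\ph$ is the rank of the identity. The dimension of $Y$ is the transcendence degree in Theorem~2. It is at most $k-2$, since $Y$ lies in the hyperplane $\sum_iy_i=0$.

If a one-parameter subgroup $[t^{a_1}:\cdots:t^{a_k}]$ stabilizes $Y$, then $\sum_it^{a_i}P_i=0$ for all $t$. Hence $\sum_{a_i=a}P_i=0$ for every integer $a$, and minimality forces all the $a_i$ to be equal. So $Y$ has finite stabilizer, and (2.5) applies.

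\pp{2.7.~Sharpness.} For $k=2$ take $1+(-1)=0$. Suppose that (0.3) is simple and minimal of rank $4(k-2)$. Let $A+B+C=0$ be the identity (0.1) in four new variables. Then
$$P_1C+\cdots+P_{k-1}C-P_kA-P_kB=0$$
is a simple identity with $k+1$ terms and rank $4(k-1)$.

A vanishing subsum cannot contain exactly one of the last two terms, since $C$ divides neither $P_kA$ nor $P_kB$. If it contains neither of them, it is empty by the minimality of (0.3). If it contains both, the same applies to its complement. So the new identity is minimal.

These examples are defined over the rationals. By (2.6), the one with $k=m+2$ terms gives a map of rank $4m$ whose image has dimension $m$ and finite stabilizer. Theorems~1 and 2 are now proved.

\pp{Remarks~2.8.} (i) The hypothesis on the stabilizer cannot be dropped. The function $x_1\cdots x_n$ is a map of rank $n$ onto $\C^*$.

\smallskip
(ii) In characteristic $p$, the polynomial $P(z)=\prod_{a\in{\mathbf F}_p^n}(z+a_1x_1+\cdots+a_nx_n)$ is additive in $z$. So $P(z)+P(z')-P(z+z')=0$ is a simple minimal identity with three terms and rank $n+2$. Examples of unbounded rank were first given in \cite{KSx}.

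\smallskip
(iii) Let $0\ne F\ne V$ be a flat. On the maximal wonderful compactification \cite{DP} of $U/\C^*$, the boundary divisor attached to $F$ is birational to $\PP(F^*)\times\PP(F^\perp)$. By the computation in (1.2), $F$ is horizontal exactly when this divisor dominates $Y$. This explains the terminology.

\head{3. Decomposable flats}%
This section proves Proposition~3. We begin with a planar statement (compare \cite{Ab}), for which we give a direct proof.

\pp{Lemma~3.1.} {\it Let $G$ be a complex vector space of dimension two, and $\D$ a set of $q\ges2$ lines through the origin. Let $A\subset G$ be a finite set containing $0$ such that the difference of any two elements of $A$ lies on a line of $\D$. Then $A\cap D=\{0\}$ for some $D\in\D$.}

\medskip\noindent
{\it Proof.} Identify $G$ with the space of linear forms in $x_1,x_2$. Choose a generator $\lambda$ of each line of $\D$, and let $Q$ be the product of these generators. Consider the derivation
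$$\theta=(\partial_2Q)\,\partial_1-(\partial_1Q)\,\partial_2.$$
For each generator $\lambda$, the polynomial $\theta(\lambda)$ is divisible by $\lambda$. Let
$$f(x,y)=\sum_{a\in A}\theta(a)\prod_{a'\in A\setminus\{a\}}\frac{y-a'}{a-a'}\ \in\ \C(x_1,x_2)[y].$$
This is the unique polynomial in $y$ of degree less than $|A|$ with $f(x,a)=\theta(a)$ for all $a\in A$. It is homogeneous of degree $q-1$ in $(x,y)$.

We claim that $f\in\C[x_1,x_2,y]$. Its coefficients can have poles only along the generators $\lambda$. Fix one of them, and let $R$ be the localization of $\C[x_1,x_2]$ at the prime ideal $(\lambda)$. Divide $A$ into congruence classes modulo $\C\lambda$. On the class of an element $a_0$, the values $\theta(a)$ are interpolated by
$$\theta(a_0)+(y-a_0)\,\theta(\lambda)/\lambda\ \in\ R[y].$$
The products $\prod(y-a)$ taken over the different classes are pairwise comaximal in $R[y]$. By the Chinese remainder theorem, some element of $R[y]$ interpolates all the values. Its remainder modulo the monic polynomial $\prod_{a\in A}(y-a)$ is $f$. So $f\in R[y]$, and the claim follows.

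We have $f(x,0)=0$, and $g=\partial_yf(x,0)$ is a form of degree $q-2$. Suppose that each line $\C\lambda$ of $\D$ contains a nonzero element $c\lambda$ of $A$. Then
$$c\,\theta(\lambda)=f(x,c\lambda)\equiv c\lambda g\mod\lambda^2,$$
and hence $g\equiv\theta(\lambda)/\lambda$ modulo $\lambda$. Consider the rational form
$$\eta=\frac gQ\,(x_1\,dx_2-x_2\,dx_1)$$
on $\PP^1$. Both $\theta$ and $x_1\,dx_2-x_2\,dx_1$ are unchanged by coordinate changes of determinant one. So to compute the residue at $\lambda=0$, we may assume $\lambda=x_1$ and $Q=x_1Q'$. Then $\theta(\lambda)/\lambda=\partial_2Q'$, so that $g(0,1)=(q-1)Q'(0,1)$, and the residue is $-(q-1)$. The sum of all residues of $\eta$ is therefore $-q(q-1)\ne0$. This is impossible. \qed

\pp{Lemma~3.2.} {\it Let $E'$ be a finite set of pairwise nonproportional nonzero vectors spanning a complex vector space $X$. Let $G\ne X$ be a flat of dimension two, and $\D$ the set of lines spanned by the elements of $E'\cap G$. Call a flat $S$ a section if $X=S\oplus G$. Assume that
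$$(S+\C v)\cap G\in\D\quad\hbox{for every section $S$ and every $v\in E'\setminus S$.}\leqno(3.2.1)$$
Then $S+D$ is decomposable for some section $S$ and some $D\in\D$.}

\medskip\noindent
{\it Proof.} Choose a section $S$ and a flat $L\subset S$ of codimension one such that
$$K=E'\cap(S\setminus L)$$
has the smallest possible number of elements. Fix $p\in K$, so that $X=L\oplus\C p\oplus G$.

Each $v\in E'$ outside $L+G$ is proportional modulo $L$ to $p+a_v$ for a unique $a_v\in G$, and $L+\C v$ is a section. Let $A$ be the set of the $a_v$. It contains $a_p=0$. If $a_v\ne a_{v'}$, then (3.2.1) for the section $L+\C v$ and the vector $v'$ shows that $a_v-a_{v'}$ lies on a line of $\D$. By Lemma~(3.1) there is $D\in\D$ with $A\cap D=\{0\}$. With $W=L+D$, this means
$$E'\cap(S+D)=K\cup(E'\cap W).\leqno(3.2.2)$$

Let $J$ be the intersection of $W$ with the span of $K$. Since $S+D=\C p\oplus W$, the span of $K$ is $\C p\oplus J$. Let $L'$ be any flat of codimension one in $W$ not containing $D$. Then $S'=L'+\C p$ is complementary to $D$ in $S+D$. So it is a section, and $S'\cap W=L'$. By (3.2.2), the set $E'\cap(S'\setminus L')$ is contained in $K$, and it equals $K$ by minimality. Thus $K\subset S'$ and $J\subset L'$.

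As this holds for every such $L'$, Lemma~(1.3) gives a decomposition $W=W'\oplus W''$ with
$$J\subset W',\qquad D\subset W'',\qquad E'\cap W\subset W'\cup W''.$$
Then $S+D=(\C p\oplus W')\oplus W''$, and the first summand contains $K$. By (3.2.2), $S+D$ is decomposable. \qed

\pp{3.3.~Proof of Proposition~3.} We may discard zero vectors and identify proportional ones. Kelly's theorem \cite{Ke} states that a finite subset of a complex projective space which is not contained in a plane has a line passing through exactly two of its points. This is the case $j=2$.

Assume the assertion for $j$, and let $E$ span a space $V$ of dimension at least $2j+2$. Choose a flat $G$ of dimension two. By the inductive hypothesis for $E/G$, there are flats $X_1,X_2$ strictly containing $G$ such that $X=X_1+X_2$ satisfies
$$X_1\cap X_2=G,\qquad\dim X=j+2,\qquad E\cap X\subset X_1\cup X_2.$$
Suppose that no flat of codimension one in $X$ is decomposable. We shall derive a contradiction.

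A section of $X_i$ will mean a flat complementary to $G$ in $X_i$. Let $\D_i$ be the set of lines $D\subset G$ such that $S+D$ is a flat for some section $S$ of $X_i$. This set is finite, since $D=(S+D)\cap G$. It contains the lines spanned by the elements of $E\cap G$. We claim the following.

\smallskip\noindent
$(**)$ {\it Let $D\in\D_2$, and let $S_1$ be any section of $X_1$. There is no decomposition $S_1+D=B'\oplus B''$ with $B'\ne0$, $D\subset B''$ and $E\cap(S_1+D)\subset B'\cup B''$.}

\smallskip
Indeed, take a section $S_2$ of $X_2$ such that $S_2+D$ is a flat. Then $H=S_1\oplus S_2\oplus D$ is a flat of codimension one in $X$, and $H\cap X_i=S_i+D$. A decomposition as in $(**)$ would make $H=B'\oplus(B''+S_2)$ decomposable.

Taking $B'=S_1$ and $B''=D$ in $(**)$, we see that $S_1+D$ contains an element of $E$ outside $S_1$. So $S_1+D$ is a flat, and $D\in\D_1$. By symmetry, $\D_1=\D_2$.

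Let $E'$ be obtained from $E\cap X_1$ by adding a generator of each line of $\D_1$ which is not already represented. The added vectors lie in $G$, so the sections of $X_1$ are the same for $E'$ as for $E$. Condition (3.2.1) holds by the definition of $\D_1$. By Lemma~(3.2), $S_1+D$ is decomposable with respect to $E'$ for some section $S_1$ and some $D\in\D_1=\D_2$. One of its two summands contains $D$, because $D$ is spanned by an element of $E'$. This contradicts $(**)$, and Proposition~3 follows.

\head{4. The case of pencils}%
It remains to prove Proposition~4.

\pp{Notation~4.1.} For $s=1,2,3$, let $E_s$ be the set of linear factors of $P_s$ up to scalars, and let $\mu_\ell$ be the multiplicity of $\ell\in E_s$. Let $E$ be the disjoint union of the $E_s$, let $V$ be its span, and put $r=\dim V$. For a flat $W$, set
$$n_s(W)=\sum_{\ell\in E_s\cap W}\mu_\ell.$$
We call $W$ {\it mixed} if it meets at least two of the $E_s$. For a mixed flat we have
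$$n_1(W)=n_2(W)=n_3(W),\leqno(4.1.1)$$
and we denote this number by $n(W)$. In particular, $n(V)=d$.

For $\dim W=2$, equation (4.1.1) is the multinet condition of \cite{FY}. To prove it in general, write $V=W\oplus W'$, and grade polynomials by their degree in the variables from $W$. The lowest part of $P_s$ has degree $n_s(W)$. It is the product of $\prod_{\ell\in E_s\cap W}\ell^{\mu_\ell}$ and a nonzero polynomial in the variables from $W'$. Suppose that the $n_s(W)$ are not all equal. Then their minimum is attained exactly twice, and the two corresponding lowest parts cancel. Since the $P_s$ are coprime, unique factorization shows that this minimum is zero. This is impossible for a mixed flat.

\pp{Lemma~4.2.} {\it The multiplicities $\mu_\ell$ satisfy $(1.4.1)$.}

\medskip\noindent
{\it Proof.} Let $W$ be a mixed flat, and $\ell\in E\setminus W$, say $\ell\in E_1$. For $\ell'\in E_2\cap W$, the plane $\C\ell+\C\ell'$ is mixed. By (4.1.1) it contains elements of $E_3$ of total multiplicity at least $\mu_{\ell'}$. These lie outside $W$, since the plane meets $W$ in $\C\ell'$. Two such planes meet only in $\C\ell$. Summing over $\ell'$, we get
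$$n(W+\C\ell)\ges n_3(W)+n_2(W)=2\,n(W).$$
A mixed flat has dimension $i\ges2$, and by iteration
$$n(W)\les2^{i-r}d\les\frac ir\,d,\leqno(4.2.1)$$
where the last inequality is strict if $i<r$. Since $\mu(W)=3n(W)$ and $\mu(V)=3d$, this proves (1.4.1) for mixed flats.

Now let $W$ be a flat of dimension $i\ges1$ which meets only one of the $E_s$. Adding a vector $\ell$ from another $E_s$ gives a mixed flat. So (4.2.1) yields
$$\mu(W)\les n(W+\C\ell)\les\frac{i+1}r\,d<\frac ir\,3d,$$
as required. \qed

\pp{4.3.~Proof of Proposition~4.} By Lemma~(4.2), we can choose a metric satisfying (1.4.2). Put $S_s=\sum_{\ell\in E_s}\mu_\ell\Pi_\ell$. We estimate
$$\sigma:=\sum_{s\ne s'}\tr(S_sS_{s'})$$
in two ways, where the sum runs over ordered pairs.

We have $S_1+S_2+S_3=(3d/r)\,{\rm id}$. Each $S_s$ is Hermitian of trace $d$, so $\tr S_s^2\ges d^2/r$. Hence
$$\sigma=\frac{9d^2}r-\sum_s\tr S_s^2\les\frac{6d^2}r.\leqno(4.3.1)$$

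For a mixed flat $F$ of dimension two, put $A_{F,s}=\sum_{\ell\in E_s\cap F}\mu_\ell\Pi_\ell$. These three operators are positive semidefinite of trace $n(F)$, and their sum has rank at most two. Therefore
$$\sum_{s\ne s'}\tr(A_{F,s}A_{F,s'})=\tr\Bigl(\sum_sA_{F,s}\Bigr)^2-\sum_s\tr A_{F,s}^2\ges\frac92\,n(F)^2-3\,n(F)^2.$$
Two vectors from different $E_s$ lie in exactly one such $F$. So the left-hand sides add up to $\sigma$. Counting the pairs in $E_1\times E_2$ with multiplicities also gives $\sum_Fn(F)^2=d^2$. Thus
$$\sigma\ges\frac32\,d^2.\leqno(4.3.2)$$
Comparing (4.3.1) and (4.3.2), we obtain $r\les4$. This proves Proposition~4.

\begin{thebibliography}{CDFV}
\bibitem[Ab]{Ab} T.~Abe, Double points of free projective line arrangements, Int. Math. Res. Not. IMRN (2022), 1811--1824.
\bibitem[Ba]{Ba} F.~Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998), 335--361.
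\bibitem[BP]{BP} M.~de Borbon and D.~Panov, The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections, arXiv:2601.15430.
\bibitem[CDFV]{CDFV} D.~Cohen, G.~Denham, M.~Falk and A.~Varchenko, Vanishing products of one-forms and critical points of master functions, Adv. Stud. Pure Math. 62 (2012), 75--107.
\bibitem[De]{De} O.~Debarre, Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties, J. reine angew. Math. 467 (1995), 187--197.
\bibitem[DP]{DP} C.~De Concini and C.~Procesi, Wonderful models of subspace arrangements, Selecta Math. (N.S.) 1 (1995), 459--494.
\bibitem[DS]{DS} Z.~Dvir and A.~Shpilka, Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits, SIAM J. Comput. 36 (2007), 1404--1434.
\bibitem[DSW]{DSW} Z.~Dvir, S.~Saraf and A.~Wigderson, Improved rank bounds for design matrices and a new proof of Kelly's theorem, Forum Math. Sigma 2 (2014), e4.
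\bibitem[FY]{FY} M.~Falk and S.~Yuzvinsky, Multinets, resonance varieties, and pencils of plane curves, Compos. Math. 143 (2007), 1069--1088.
\bibitem[Fo]{Fo} J.~Forster, A linear lower bound on the unbounded error probabilistic communication complexity, J. Comput. System Sci. 65 (2002), 612--625.
\bibitem[GK]{GK} J.~Geelen and M.E.~Kroeker, A Sylvester--Gallai-type theorem for complex-representable matroids, Discrete Comput. Geom. 73 (2025).
\bibitem[KS]{KS} N.~Kayal and S.~Saraf, Blackbox polynomial identity testing for depth 3 circuits, Proc. 50th IEEE Symposium on Foundations of Computer Science (2009), 198--207.
\bibitem[KSx]{KSx} N.~Kayal and N.~Saxena, Polynomial identity testing for depth 3 circuits, Comput. Complexity 16 (2007), 115--138.
\bibitem[Ke]{Ke} L.M.~Kelly, A resolution of the Sylvester--Gallai problem of J.-P.~Serre, Discrete Comput. Geom. 1 (1986), 101--104.
\bibitem[PY]{PY} J.V.~Pereira and S.~Yuzvinsky, Completely reducible hypersurfaces in a pencil, Adv. Math. 219 (2008), 672--688.
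\bibitem[SS]{SS} N.~Saxena and C.~Seshadhri, From Sylvester--Gallai configurations to rank bounds: improved blackbox identity test for depth-3 circuits, J. ACM 60 (2013), Art.~33.
\end{thebibliography}
\end{document}
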